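# The centre of the fundamental group of a finite aspherical complex is finitely generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a closed aspherical manifold, or of any finite aspherical complex, has finitely generated centre. We also prove the central part of Burghelea's conjecture. Both results follow from one theorem: if $\mathbb Q\Gamma$ admits a perfect complex with nonzero finite-dimensional homology, then $\Gamma$ has finite rational cohomological dimension.

## 1. Introduction

A group is *of type FP over $\mathbb Q$* if the trivial module $\mathbb Q$ has a finite resolution by finitely generated projective modules. Equivalently, the group is $FP_\infty$ over $\mathbb Q$ and has $\mathrm{cd}_{\mathbb Q}<\infty$. Such a group $G$ is a *rational Poincaré duality group* if $H^*(G;\mathbb QG)$ has total dimension one.

### The problems and previous results

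**Problem 1.** Is the centre of the fundamental group of a closed aspherical manifold finitely generated?

**Problem 2** (the central part of Burghelea's conjecture). If $G$ is such a group and $z\in G$ is central, does $H^*(G/\langle z\rangle;\mathbb Q)$ vanish in high degrees?

Both are recorded as open by Hebestreit, Land, Lück and Randal-Williams [HLLR]. The first was open even for Poincaré duality groups of dimension four [Hi]. The second is a hypothesis of the main theorem of [HLLR]; see [Bus] for a recent discussion. It is a case of Burghelea's 1985 conjecture [Bu] on the periodic cyclic homology of groups with a finite classifying space.

The previous results known to me restrict the group or assume that a quotient is homologically small.

- Finitely generated groups of cohomological dimension at most two have finitely generated centre [Bi, Cor. 8.9].
- Kropholler [K] proved that $FP_\infty$ groups in his class $\mathbf H\mathfrak F$ have finite $\mathrm{cd}_{\mathbb Q}$ and bounded torsion. This settles both problems when the relevant central quotients lie in $\mathbf H\mathfrak F$.
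- Burghelea's conjecture is known for torsion-free solvable groups and characteristic-zero linear groups of finite rational homological dimension, and when $\mathrm{cd}_{\mathbb Q}\le2$ [E]. It is also known for hyperbolic and arithmetic groups [J], and for further geometric classes [EM]. Dranishnikov [Dr] treats the case where the reduced centralisers are assumed to have zero rational homology in infinitely many degrees.
- For finite complexes with homotopy finite universal cover, Damian [Dam] bounds the dimension of $\pi_1$ when it is polycyclic. For closed manifolds with such a cover, Stark [St] proves that $\pi_1$ is virtually a Poincaré duality group, assuming that its virtual cohomological dimension is finite.

### New results

**Theorem A.** *Let $G$ be of type $FP_\infty$ over $\mathbb Z$ with $\mathrm{cd}_{\mathbb Q}G<\infty$. Then the centre of $G$ is finitely generated. In particular, this holds for fundamental groups of finite aspherical complexes and closed aspherical manifolds, and for all Poincaré duality groups over $\mathbb Z$.*

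**Theorem B.** *Let $G$ be of type FP over $\mathbb Q$ and let $z\in G$ be central of infinite order. Then $G/\langle z\rangle$ is of type FP over $\mathbb Q$, and $\mathrm{cd}_{\mathbb Q}(G/\langle z\rangle)=\mathrm{cd}_{\mathbb Q}G-1$. In particular, the central part of Burghelea's conjecture is true.*

**Theorem C.** *Let $\Gamma$ be any group. Let $C$ be a bounded chain complex of finitely generated projective $\mathbb Q\Gamma$-modules, zero above degree $n$. Suppose that $0<\dim_{\mathbb Q}H_*(C)<\infty$, and let $h$ be the top degree of $H_*(C)$. Then $\Gamma$ is of type FP over $\mathbb Q$, and $\mathrm{cd}_{\mathbb Q}\Gamma\le n-h$.*

Characteristic zero is essential, as the complex $\mathbb F_p[\mathbb Z/p]$ in degree zero shows. Section 6 gives consequences for group extensions, covering spaces and string topology. We do not prove Burghelea's conjecture at elements whose centraliser is not of type FP over $\mathbb Q$.

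### Method and credit

The setting is related to that of Vaintrob [V], who studies free loops on an aspherical manifold $M$, and their rotation. A lifted triangulation of $M$ gives a finite free resolution. Let $z\ne1$ be central in $G=\pi_1M$. The component $L_zM$ of the free loop space is equivalent to $M$, and its homotopy quotient by rotation is $B(G/\langle z\rangle)$.

Dividing the finite resolution by $z$ gives a perfect complex over $\mathbb Q[G/\langle z\rangle]$ with the homology of a circle. It produces an eventually periodic resolution, whose differentials involve only finitely many group elements. Sections 2 and 3 show that such a resolution must eventually split. Sections 4 and 5 reduce Theorem C to this periodic situation.

The principle that high-degree cycles built from edge paths vanish is, as I recall it, the geometric ingredient in OpenAI's proof of the Bass trace conjecture [O]. I claim no priority for it. Section 2 proves in full the chain-level form that we need, and no result of [O] is used. That proof combines a distance average as in Gromov's smoothing [Gr], the exponential shifts of Miller, Peng and Xu [MPX], and Moser–Tardos resampling [MT]. The killing of even classes in Section 4 is in the spirit of Mathew [Ma].

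## 2. A chain map that kills long paths

For a set $X$, let $E_j(X)$ be the complex vector space with basis $X^{j+1}$, with the usual simplicial boundary. Then $E_*(\Gamma)$ is a free resolution of $\mathbb C$ over $\mathbb C\Gamma$.

Let $S$ be a finite symmetric generating set of $\Gamma$ containing $1$, and let $d$ be the left-invariant word metric. An *$m$-path* is a tuple $(x_0,\dots,x_m)$ with $d(x_{i-1},x_i)\le1$ for all $i$.

**Theorem 2.1.** *For every sufficiently large $m$ there is an augmentation-preserving $\mathbb C\Gamma$-chain map $T:E_*(\Gamma)\to E_*(\Gamma)$ that vanishes on all $m$-paths.*

We need two lemmas. The first is an invariant form of the Lovász local lemma, proved by the argument of [MT].

**Lemma 2.2.** *Let $W\subset\Gamma$ be finite and nonempty, and put $D=|WW^{-1}|$. Let $\mu$ be a probability measure on $[0,\infty)$, and let $\mathcal B\subset[0,\infty)^W$ be Borel with $q=\mu^W(\mathcal B)<1/(eD)$. Call $\xi\in[0,\infty)^\Gamma$ bad at $g$ if $(\xi_{gw})_{w\in W}\in\mathcal B$. Then there is a random $\xi$ with $\Gamma$-invariant law that is almost surely bad nowhere.*

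*Proof.* Call $g,g'$ adjacent if their *windows* $gW,g'W$ meet. Each $g$ is adjacent to $D$ elements, including itself. Take independent variables $X_{x,j}$ ($x\in\Gamma$, $j\ge0$) with law $\mu$, and start with $\xi_x=X_{x,0}$.

In each round, give all elements of $\Gamma$ fresh independent uniform labels. Call $g$ active if its label is the largest among the elements adjacent to it. Distinct active elements have disjoint windows. If $g$ is active and $\xi$ is bad at $g$, *resample* $g$: for each $x\in gW$, replace $\xi_x$ by the next unused $X_{x,j}$.

It suffices to show that each $g$ is almost surely resampled only finitely often. Then every $\xi_x$ stabilises. The limit is bad nowhere, since each $g$ is active infinitely often. Its law is invariant, since the procedure is equivariant.

To a resampling of $g$ we attach a finite tree with root labelled $g$. Go through the resamplings of earlier rounds in reverse order of rounds. If the resampled element is adjacent to the label of an existing node, attach it as a child of a deepest such node. Otherwise ignore it.

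If two nodes have adjacent labels, the earlier resampling is strictly deeper. In particular, siblings have distinct labels. So there are at most $\binom{Dk}{k-1}\le(eD)^k$ possible trees with $k$ nodes. Distinct resamplings of $g$ give distinct trees, because the trees contain different numbers of nodes labelled $g$.

Let $x$ lie in the window of a node $v$. Just before the resampling $v$, the value of $\xi_x$ was $X_{x,j}$, where $j$ is the number of deeper nodes whose windows contain $x$. Thus a given tree with $k$ nodes can occur only if $k$ specified disjoint families of the variables $X_{x,j}$ all lie in $\mathcal B$. This has probability $q^k$. The expected number of resamplings of $g$ is therefore at most $\sum_k(eDq)^k<\infty$. ∎

**Lemma 2.3.** *Let $(\phi_x)_{x\in W}$ be finitely many affine functions on $\Theta=\{0\le t_1\le\dots\le t_m\le1\}$, with all partial derivatives in $[-1,1]$. Let the $\xi_x$ be independent exponential variables of rate $\beta$. The probability that, for some $t\in\Theta$, at least $m+1$ indices attain $\max_x(\xi_x-\phi_x(t))$ is at most*
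$$\frac{\beta^m(m+1)^{(m+1)/2}}{(m+1)!}\le\beta^m\Big(\frac e{\sqrt{m+1}}\Big)^{m+1}.$$

*Proof.* Let $f_x(t,u)$ be the density at $u$ of $\xi_x-\phi_x(t)$, and let $F_x(t,u)$ be the probability that this variable exceeds $u$. Then $f_x\le\beta F_x$.

For $I\subset W$ with $|I|=m+1$, consider the affine map
$$\Psi_I:\Theta\times\mathbb R\to\mathbb R^I,\qquad(t,u)\mapsto(u+\phi_x(t))_{x\in I}.$$
By Hadamard's inequality, its Jacobian has absolute value at most $J=(m+1)^{(m+1)/2}$.

All indices of $I$ attain the maximum at a common point exactly when there is $(t,u)$ with $\xi|_I=\Psi_I(t,u)$ and $\xi_x\le u+\phi_x(t)$ for $x\notin I$. If the Jacobian is zero, this event has probability zero. Otherwise, by change of variables, its probability is at most
$$J\int_\Theta\int_{\mathbb R}\prod_{x\in I}f_x\prod_{x\notin I}(1-F_x)\,du\,dt.$$

For fixed $t$, the $(m+1)$-st largest of the variables $\xi_x-\phi_x(t)$ has density
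$$\rho_t(u)=\sum_{|I|=m+1}\ \sum_{y\in I}f_y\prod_{x\in I\setminus y}F_x\prod_{x\notin I}(1-F_x).$$
So the sum over $I$ of the integrands above is at most $\beta^m\rho_t(u)/(m+1)$. Now use $\int\rho_t\,du\le1$ and $\operatorname{vol}\Theta=1/m!$. ∎

*Proof of Theorem 2.1.* Let $\Delta$ be the convex set of finitely supported probability measures on $\Gamma$. For $\xi\in[0,\infty)^\Gamma$, define the *score* of $x\in\Gamma$ at $p\in\Delta$ by
$$h_x(p)=\xi_x-\phi_x(p),\qquad\phi_x(p)=\sum_yp(y)\,d(x,y).$$
The measures supported on an $m$-path $(x_0,\dots,x_m)$ are those of the form $\sum_{i=0}^m(t_{i+1}-t_i)\delta_{x_i}$, with $t\in\Theta$, $t_0=0$ and $t_{m+1}=1$. In these coordinates,
$$\partial\phi_x/\partial t_i=d(x,x_{i-1})-d(x,x_i)\in[-1,1].$$

*Step 1: choosing $\xi$.* Put $s=\max(2,|S|)$ and $\beta=9\log s$. Let $W$ be the ball of radius $4m$ about $1$, so that $D\le s^{8m}$. For $\eta\in[0,1]$, let $\mathcal B_\eta$ be the set of $\xi\in[0,\infty)^W$ satisfying at least one of the following conditions:

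- $\xi_1>m$;
- for some $p$ supported on an $m$-path starting at $1$, at least $m+1$ points $x\in W$ satisfy $h_x(p)\ge\max_{y\in W}h_y(p)-\eta$.

At most $s^m$ paths start at $1$. For the exponential law $\mu$ of rate $\beta$, Lemma 2.3 gives
$$\mu^W(\mathcal B_0)\le s^{-9m}+(s\beta)^m\Big(\frac e{\sqrt{m+1}}\Big)^{m+1}<\frac1{e\,s^{8m}}$$
for all large $m$. Fix such an $m$. By compactness of $\Theta$, the Borel sets $\mathcal B_\eta$ decrease to $\mathcal B_0$ as $\eta\downarrow0$. So Lemma 2.2 applies to $\mathcal B_\eta$ for some $\eta\in(0,1]$. The resulting invariant random field $\xi$ takes values in $[0,m]$.

Let $p$ be supported on an $m$-path starting at $g$. Then $h_g(p)\ge-m$, while $h_x(p)\le2m-d(g,x)$ for every $x$. So every point whose score is within $\eta$ of the maximum over $\Gamma$ has distance at most $3m+1$ from $g$, and lies in $gW$. Hence, almost surely:

$(*)$ For every $p$ supported on an $m$-path, at most $m$ points of $\Gamma$ have score at $p$ within $\eta$ of the maximum.

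*Step 2: defining $T$.* For $p\in\Delta$, let $v(p)\in\Gamma$ be a point of maximal score. Break ties using one further independent family of i.i.d. uniform labels on $\Gamma$. Since $\xi$ is bounded, $v(p)$ lies in a finite set depending only on $p$. The random maps $v$ and $gvg^{-1}$ have the same law for every $g\in\Gamma$. Applying $v$ to vertices gives a random chain map $v_*:E_*(\Delta)\to E_*(\Gamma)$.

Let $\mathrm{sd}:E_*(\Delta)\to E_*(\Delta)$ be barycentric subdivision of affine chains, and let
$$\mathrm{Alt}(y_0,\dots,y_j)=\frac1{(j+1)!}\sum_\pi\operatorname{sgn}(\pi)\,(y_{\pi(0)},\dots,y_{\pi(j)}).$$
Both are equivariant augmentation-preserving chain maps. Choose $N$ so that all simplices in the $N$-fold subdivision of any affine $m$-simplex in $\Delta$ have $\ell^1$-diameter at most $\eta/(10m)$. Embed $\Gamma$ in $\Delta$ by point masses, and put
$$T=\mathbb E\big[\mathrm{Alt}\circ v_*\circ\mathrm{sd}^N\big].$$
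On each basis element this is the expectation of a chain that takes finitely many values. So $T$ is a well-defined augmentation-preserving chain map. It is equivariant because the law of $v$ is invariant.

*Step 3: vanishing.* Let $(p_0,\dots,p_m)$ be a simplex in the subdivision of an $m$-path starting at $g$. All the points $v(p_i)$ lie in $gW$. Points of $gW$ are within $5m$ of every vertex of the path, so $|h_x(p_i)-h_x(p_0)|\le\eta/2$ for $x\in gW$. Therefore
$$h_{v(p_i)}(p_0)\ge h_{v(p_i)}(p_i)-\tfrac\eta2\ge h_{v(p_0)}(p_i)-\tfrac\eta2\ge h_{v(p_0)}(p_0)-\eta.$$
By $(*)$, two of the $m+1$ points $v(p_i)$ coincide. So $\mathrm{Alt}$ kills $(v(p_0),\dots,v(p_m))$. ∎

## 3. Periodicity forces finite projective dimension

Let a finitely generated group $\Gamma$ act on a commutative $\mathbb C$-algebra $\mathcal O$ of finite global dimension. Let $R=\mathcal O\rtimes\Gamma$ be the skew group ring. The basic case is $\mathcal O=\mathbb C$ and $R=\mathbb C\Gamma$.

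**Lemma 3.1.** *Let $M$ be an $R$-module that is projective over $\mathcal O$. If $M$ has a periodic resolution $P$ by finitely generated projective $R$-modules, then $M$ has finite projective dimension.*

*Proof.* Add a complement with zero differential to each $P_j$, choosing the complements periodically. This makes $P$ a direct summand of a periodic complex $F$ of finitely generated free modules. Extend the augmentation by zero to $\epsilon:F_0\to M$. In periodically chosen bases, only finitely many matrices occur as differentials of $F$. So all their entries lie in $\sum_{\gamma\in S}\mathcal O\gamma$ for some finite symmetric generating set $S\ni1$.

Consider $E_*(\Gamma)\otimes_{\mathbb C}M$, with $\Gamma$ acting diagonally and $\mathcal O$ acting on $M$. Each term is a direct sum of copies of $R\otimes_{\mathcal O}M$. So this complex is a projective $R$-resolution of $M$. It has the $\mathbb C$-linear contracting homotopy
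$$c\big((x_0,\dots,x_j)\otimes a\big)=(1,x_0,\dots,x_j)\otimes a.$$
Define an $R$-linear chain map $\varphi:F\to E_*(\Gamma)\otimes M$ on basis elements $b$ by
$$\varphi_0(b)=(1)\otimes\epsilon(b),\qquad\varphi_j(b)=c\,\varphi_{j-1}(\partial b).$$
If $(1,x_1,\dots,x_{j-1})$ is a path and $\gamma\in S$, then $(1,\gamma,\gamma x_1,\dots,\gamma x_{j-1})$ is a path. By induction, $\varphi_j(b)$ is a sum of terms $\sigma\otimes a$ in which $\sigma$ is a $j$-path starting at $1$.

Take $m$ and $T$ from Theorem 2.1. Then $(T\otimes1)\varphi|_P$ is a map of projective resolutions that lifts $\mathrm{id}_M$ and vanishes in degree $m$. The map it induces on $\mathrm{Ext}^m_R(M,-)$ is both an isomorphism and zero. Hence $\mathrm{Ext}^m_R(M,-)=0$. ∎

Call an object of the derived category $D(R)$ *of finite type* if it has bounded homology and is represented by a bounded-below chain complex of finitely generated projectives. These objects are closed under shifts and cones. An object is *perfect* if the representing complex can be chosen bounded. Our shift convention is $X[k]_j=X_{j-k}$.

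**Proposition 3.2.** *Let $X$ be of finite type. If a map $t:X\to X[k]$ with $k\ge1$ has perfect cone, then $X$ is perfect.*

*Proof.* Represent $X$ by a complex $P$ as above, and $t$ by a chain map. Put $N_j=\operatorname{coker}(P_{j+1}\to P_j)$. Choose $j$ so large that the following hold.

- $P$ is exact in degrees above $j$. Then $\mathrm{Ext}^1_R(N_i,L)=H^{i+1}\mathrm{Hom}_R(P,L)$ for all $i\ge j$ and all modules $L$.
- $N_j$ is projective over $\mathcal O$. This holds for high syzygies because $\mathcal O$ has finite global dimension.
- The map $f:N_{j+k}\to N_j$ induced by $t$ gives an isomorphism $f^*$ on $\mathrm{Ext}^1_R(-,L)$ for all $L$. This holds because the cone of $t$ is perfect.

Let $K$ be the kernel of the surjection $N_{j+k}\oplus P_j\to N_j$ given by $f$ and the projection. The class of this extension is killed by $f^*$, so it is zero. Thus
$$M:=N_{j+k}\oplus P_j\cong N_j\oplus K.$$
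Surjectivity of $f^*$ now gives $\mathrm{Ext}^1_R(K,-)=0$. So $K$ is a finitely generated projective module.

In the exact sequence
$$0\to N_{j+k}\to P_{j+k-1}\to\dots\to P_j\to N_j\to0,$$
add $P_j$ to the first two terms and $K$ to the last two, with identity maps between the added copies. Both ends become $M$, and splicing gives a periodic resolution of $M$. By Lemma 3.1, $M$ has finite projective dimension. So does $N_j$, and hence $X$ is perfect. ∎

## 4. Thick subcategories over a connected commutative dg algebra

In this section, *algebra* means a non-negatively graded, graded-commutative, augmented differential graded $\mathbb C$-algebra $A$, with differential of degree $+1$ and $H^0(A)=\mathbb C$. Tensor products of dg modules are derived.

Let $\mathcal P(A)$ be the smallest strictly full triangulated subcategory of $D(A)$ containing $A$. A strictly full triangulated subcategory of $\mathcal P(A)$ is *thick* if it is closed under direct summands in $\mathcal P(A)$.

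An *odd tower* is a finite sequence $A=A_0\subset\dots\subset A_r$ with $A_i=A_{i-1}\otimes\Lambda(y_i)$. Here $y_i$ is an exterior generator of positive odd degree, and $dy_i$ is a cocycle of $A_{i-1}$. Each $A_i$ lies in $\mathcal P(A)$. Up to shift, it is the cone of a map of $A$-modules
$$A_{i-1}\to A_{i-1}[\,|y_i|+1\,].\tag{1}$$

**Proposition 4.1.** *Every nonzero thick subcategory $\mathcal J\subset\mathcal P(A)$ contains the last term of some odd tower.*

We first treat a case in which no tower is needed.

**Lemma 4.2.** *Let $B$ be an algebra with $H^{2i}(B)=0$ for all $i>0$. Then every nonzero thick subcategory of $\mathcal P(B)$ contains $B$.*

*Proof.* For $M\in\mathcal P(B)$, put $\overline M=H^*(\mathbb C\otimes_BM)$. Call $\dim\overline M$, which is finite, the *rank* of $M$. Call $M$ *even* or *odd* if $\overline M$ is concentrated in degrees of that parity.

*(a) If $M\ne0$, there is a triangle $B[b]\to M\to M''$ for which $0\to\overline{B[b]}\to\overline M\to\overline{M''}\to0$ is exact.*

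Construct a semifree resolution $K$ of $\mathbb C$ by starting from $B$ and repeatedly attaching free generators to kill a basis of the positive-degree cohomology. The new generators have degree at least $0$. No new $H^0$ appears, since the generators of degree $0$ kill linearly independent classes.

Thus $K/B$ is filtered by sums of modules $B[-i]$ with $i\ge0$. Let $j$ be the lowest degree with $H^j(M)\ne0$. Then $H^{j-1}((K/B)\otimes_BM)=0$, so $H^j(M)\to\overline M$ is injective. Any nonzero class in $H^j(M)$ gives the required triangle.

In particular, modules of rank zero vanish, and modules of rank one are shifts of $B$.

*(b) If $f:M\to N$ is a map of even modules and $\overline f=0$, then $f=0$.*

We induct on the sum of the ranks. If both ranks are at most one, the claim is the hypothesis on $H^*(B)$.

If $N$ has rank at least two, take its triangle $B[b]\to N\to N''$ from (a). By induction the composite $M\to N''$ is zero, so $f$ lifts to $f':M\to B[b]$. Since $\overline{B[b]}\to\overline N$ is injective, $\overline{f'}=0$. So $f'=0$ by induction.

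If $M$ has rank at least two, use its triangle instead. By induction $f$ vanishes on $B[b]$, so it factors through $f'':M''\to N$. Since $\overline M\to\overline{M''}$ is surjective, $\overline{f''}=0$. So $f''=0$.

*(c) Every $M$ is the direct sum of an even and an odd module.*

We induct on the rank. Take the triangle from (a), shifting $M$ so that $b$ is even. Write $M''=M_{\rm ev}\oplus M_{\rm odd}$. The connecting map $\delta:M''\to B[b+1]$ has $\overline\delta=0$. By (b), shifted by one, $\delta$ vanishes on $M_{\rm odd}$. So $M$ is the sum of $M_{\rm odd}$ and the fibre of $\delta|_{M_{\rm ev}}$, and this fibre is even.

*(d) Conclusion.* Choose a nonzero $M$ of least rank $r$ in the given thick subcategory. By (c) and a shift, we may assume that $M$ is even. By (a), there is $v:B[b]\to M$ with $\overline v$ injective. Applying (a) $r-1$ times gives $u:M\to B[a]$ with $\overline u$ surjective. Both $a$ and $b$ are even.

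The composite $w=v[a-b]\circ u:M\to M[a-b]$ induces a linear map $\overline w$ of rank one. So $\overline{\operatorname{cone}(w)}$ has dimension $r-1$ in each parity. By (c), $\operatorname{cone}(w)$ has a summand of rank $r-1$. Minimality forces $r=1$, so $M$ is a shift of $B$. ∎

*Proof of Proposition 4.1.* Adjoin exterior generators of positive odd degree to $A$ to kill all its positive even cohomology. Repeat this countably many times, and let $B$ be the union. Since $B^0=A^0$, this is an algebra in our sense, and it satisfies the hypothesis of Lemma 4.2. It is the directed union of subalgebras $A'$, each the last term of an odd tower.

Choose $0\ne M\in\mathcal J$. The $A$-module $B/A$ is filtered by sums of modules $A[-i]$ with $i\ge1$. So the lowest cohomology group of $M$ injects into $H^*(B\otimes_AM)$, and $B\otimes_AM\ne0$. By Lemma 4.2, $B$ is a retract of a module obtained from $B\otimes_AM$ by finitely many shifts and cones.

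For $X,Y\in\mathcal P(A')$ we have
$$\mathrm{Hom}_{D(B)}(B\otimes_{A'}X,\,B\otimes_{A'}Y)=\varinjlim_{A''\supset A'}\mathrm{Hom}_{D(A'')}(A''\otimes_{A'}X,\,A''\otimes_{A'}Y).$$
This is clear when $X$ and $Y$ are shifts of $A'$, and it follows in general from the five lemma.

So the finitely many maps defining the cones and the retraction, together with the retraction identity, descend to some $A'$. That is, $A'$ is a retract of a module obtained from $A'\otimes_AM$ by shifts and cones. Now restrict scalars to $A$. Since $A'\in\mathcal P(A)$, the module $A'\otimes_AM$ is obtained from $M$ by shifts and cones. Hence $A'\in\mathcal J$. ∎

## 5. Proof of Theorem C

After shifting $C$ and splitting off a contractible summand, we may assume that $C_j=0$ for $j<0$ and that $H_0(C)\ne0$. Write $H_j=H_j(C)$.

### Step 1: $\Gamma$ is $FP_\infty$ over $\mathbb Q$

The module $\mathbb Q$ is $FP_0$. Suppose that it is $FP_r$. Tensoring a resolution with a finite-dimensional module shows that every finite-dimensional module is $FP_r$.

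Let $Z_j$ and $B_j$ be the cycles and boundaries of $C$. We have exact sequences
$$0\to B_j\to Z_j\to H_j\to0,\qquad0\to Z_j\to C_j\to B_{j-1}\to0.$$
By the usual rules for finiteness in short exact sequences [Bi, §1], downward induction shows that every $B_j$ is $FP_r$. So $H_0=C_0/B_0$ is $FP_{r+1}$. The same is then true of $H_0\otimes H_0^*$. In characteristic zero, $\mathbb Q$ is a direct summand of this module, so $\mathbb Q$ is $FP_{r+1}$.

Thus $\Gamma$ is $FP_\infty$ over $\mathbb Q$. In particular, it is finitely generated.

### Step 2: trivialising the homology modules

Let $V$ be the direct sum of the composition factors of the $\mathbb C\Gamma$-module $H_*(C)\otimes\mathbb C$. Let $\mathbf G$ be the Zariski closure of the image of $\Gamma$ in $GL(V)$. It has a faithful semisimple representation, so it is linearly reductive. Let $\mathcal O=\mathbb C[\mathbf G]$ be its ring of regular functions, with $\Gamma$ acting by left translation. Put $R=\mathcal O\rtimes\Gamma$. We use four facts.

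1. $\mathcal O$ has finite global dimension, because $\mathbf G$ is smooth.
2. $\mathcal O^\Gamma=\mathbb C$, by Zariski density.
3. $\mathbb C$ is a direct summand of the $\Gamma$-module $\mathcal O$, by linear reductivity.
4. If $U$ is one of the composition factors, then $\mathcal O\otimes U\cong\mathcal O^{\dim U}$ as $R$-modules. Indeed, $\mathcal O\otimes U$ is the space of regular maps $\mathbf G\to U$. The maps $x\mapsto xu$, for $u$ in a basis of $U$, form a $\Gamma$-invariant $\mathcal O$-basis.

The functor $R\otimes_{\mathbb Q\Gamma}-=\mathcal O\otimes_{\mathbb Q}-$ is exact. By Step 1, $\mathcal O$ is therefore of finite type in $D(R)$. The complex $\mathcal O\otimes_{\mathbb Q}C$ is nonzero and perfect. By fact 4, it lies in the triangulated subcategory generated by $\mathcal O$.

### Step 3: a commutative model for that subcategory

For a finite nonempty set $F\subset\Gamma$, let $\Omega(F)$ be the dg algebra of complex polynomial differential forms on the simplex with vertex set $F$. Put
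$$\Omega^j=\varprojlim_F\ \mathcal O\otimes\Omega^j(F),$$
where the limit is along restrictions to faces. Then $\Omega$ is a graded-commutative dg $\mathcal O$-algebra with a diagonal action of $\Gamma$.

The inclusion $\mathcal O\to\Omega$ is a quasi-isomorphism. Indeed, the Poincaré lemma homotopies given by radial contraction to the vertex $1$ are compatible for all $F\ni1$.

Each $\Omega^j$ is injective over $\mathbb C\Gamma$. To see this, let $b_g\in\Omega^0$ be the barycentric coordinate of the vertex $g$, and consider
$$\mathrm{Map}(\Gamma,\Omega^j)\to\Omega^j,\qquad\psi\mapsto\sum_gb_g\psi(g).$$
The sum is finite on every simplex. This map is equivariant for the action $(\gamma\psi)(g)=\gamma\psi(\gamma^{-1}g)$, and it is a retraction onto the constant maps. Its source is a coinduced module, hence injective.

Put $A=\Omega^\Gamma$. Then $H^0(A)=\mathcal O^\Gamma=\mathbb C$. Evaluation at a vertex and at a point of $\mathbf G$ gives an augmentation. So $A$ is an algebra in the sense of Section 4.

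The actions of $R$ and $A$ on $\Omega$ commute. We obtain an exact functor
$$\Phi=\Omega\otimes^{\mathbf L}_A-:\mathcal P(A)\to D(R),\qquad\Phi(A)=\Omega\simeq\mathcal O.$$
Adjunction and the injectivity of the $\Omega^j$ give
$$\mathrm{Hom}_{D(R)}(\mathcal O,\Omega[j])=\mathrm{Hom}_{D(\mathbb C\Gamma)}(\mathbb C,\Omega[j])=H^j(A).$$
Under this identification, $\Phi$ sends multiplication by a cocycle of $A$ to the class of that cocycle, up to sign. So $\Phi$ is fully faithful on shifts of $A$, and hence on $\mathcal P(A)$ by the five lemma. Its essential image is the triangulated subcategory generated by $\mathcal O$. Every object in this image is of finite type.

### Step 4: the dimension is finite

Let $\mathcal J=\{M\in\mathcal P(A):\Phi(M)\text{ is perfect}\}$. This subcategory is thick, and it is nonzero by Step 2. Proposition 4.1 gives an odd tower with $A_r\in\mathcal J$.

If $A_i\in\mathcal J$, then Proposition 3.2, applied to the image of (1) under $\Phi$, shows that $A_{i-1}\in\mathcal J$. By downward induction $A\in\mathcal J$. That is, $\mathcal O$ has finite projective dimension over $R$.

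For every $\mathbb Q\Gamma$-module $L$, we have
$$H^j(\Gamma;\mathcal O\otimes_{\mathbb Q}L)=\mathrm{Ext}^j_R(\mathcal O,\mathcal O\otimes_{\mathbb Q}L).$$
This vanishes for $j>\mathrm{pd}_R\mathcal O$. By fact 3, $L$ is a direct summand of $\mathcal O\otimes_{\mathbb Q}L$. Hence $\mathrm{cd}_{\mathbb Q}\Gamma<\infty$, and $\Gamma$ is of type FP over $\mathbb Q$.

### Step 5: the bound

We use the following *corner principle*. Suppose a cohomological spectral sequence has $E_2^{pq}\cong U^p\otimes V^q$, where $U$ and $V$ are nonzero graded vector spaces concentrated in finitely many degrees. No differential enters or leaves the term in which $p,q$ are both maximal, or the term in which both are minimal. So these terms are the highest and lowest nonzero groups of the abutment.

Since $H_q^*\otimes\mathbb Q\Gamma$ is free of rank $\dim H_q$, the hyper-Ext spectral sequence has the form
$$E_2^{pq}=\mathrm{Ext}^p_{\mathbb Q\Gamma}(H_q,\mathbb Q\Gamma)\cong H^p(\Gamma;\mathbb Q\Gamma)\otimes H_q^*\ \Longrightarrow\ H^{p+q}\mathrm{Hom}_{\mathbb Q\Gamma}(C,\mathbb Q\Gamma).\tag{2}$$
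For a group of type FP over $\mathbb Q$, the top degree of $H^*(\Gamma;\mathbb Q\Gamma)$ is $\mathrm{cd}_{\mathbb Q}\Gamma$. The abutment vanishes above degree $n$. So $\mathrm{cd}_{\mathbb Q}\Gamma+h\le n$. ∎

## 6. Theorems A and B, and further consequences

Fel'dman's dimension formula for group extensions [Bi, §5] assumes that the quotient has finite dimension. Over $\mathbb Q$, for groups of type FP, that assumption can now be removed.

**Corollary 6.1.** *Let $G$ be of type FP over $\mathbb Q$, and let $N$ be a normal subgroup with $\dim H_*(N;\mathbb Q)<\infty$. Then $\Gamma=G/N$ is of type FP over $\mathbb Q$. If $N$ is itself of type FP over $\mathbb Q$, then*
$$\mathrm{cd}_{\mathbb Q}G=\mathrm{cd}_{\mathbb Q}N+\mathrm{cd}_{\mathbb Q}\Gamma.$$
*If in addition $G$ is a rational Poincaré duality group, then so are $N$ and $\Gamma$.*

*Proof.* Let $P$ be a finite resolution of $\mathbb Q$ by finitely generated projective $\mathbb QG$-modules. The complex $\mathbb Q\otimes_{\mathbb QN}P$ has homology $H_*(N;\mathbb Q)$, so Theorem C applies to it.

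Now let $N$ be of type FP over $\mathbb Q$. Then $H^q(N;-)$ commutes with direct sums. Decomposing $\mathbb QG$ by cosets shows that $H^q(N;\mathbb QG)$ is the free $\mathbb Q\Gamma$-module on the vector space $H^q(N;\mathbb QN)$. The Lyndon–Hochschild–Serre spectral sequence therefore reads
$$H^p(\Gamma;\mathbb Q\Gamma)\otimes H^q(N;\mathbb QN)\ \Longrightarrow\ H^{p+q}(G;\mathbb QG).$$
The remaining claims follow from the corner principle. ∎

**Proof of Theorem B.** Apply Corollary 6.1 with $N=\langle z\rangle$. For the last assertion, note that the fundamental group of a closed aspherical manifold is torsion-free and of type FP. ∎

**Proof of Theorem A.** The torsion-free rank of the centre $Z(G)$ is at most $\mathrm{cd}_{\mathbb Q}G$. So there is a subgroup $L\cong\mathbb Z^r$ of $Z(G)$ with $Z(G)/L$ torsion. Put $\Gamma=G/L$. By Corollary 6.1, $c=\mathrm{cd}_{\mathbb Q}\Gamma$ is finite. Also, $\Gamma$ is $FP_\infty$ over $\mathbb Z$, since a quotient of an $FP_\infty$ group by an $FP_\infty$ normal subgroup is $FP_\infty$ [Bi, Prop. 2.7].

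These two properties bound the orders of the finite subgroups of $\Gamma$. This is due to Kropholler [K], and we recall the argument. Take a resolution $P$ of $\mathbb Z$ by finitely generated free $\mathbb Z\Gamma$-modules, and put $N_j=\operatorname{coker}(P_{j+1}\to P_j)$. The extension $0\to N_{c+1}\to P_c\to N_c\to0$ has a class in $H^{c+1}(\Gamma;N_{c+1})$. This group is torsion, because
$$H^{c+1}(\Gamma;N_{c+1})\otimes\mathbb Q=H^{c+1}(\Gamma;N_{c+1}\otimes\mathbb Q)=0.$$
So $a\cdot\mathrm{id}_{N_c}$ factors through $P_c$ for some integer $a\ge1$. For every finite subgroup $K\le\Gamma$, it follows that $a$ annihilates the Tate cohomology group
$$\widehat H^c(K;N_c)\cong\widehat H^0(K;\mathbb Z)=\mathbb Z/|K|.$$
Thus $|K|$ divides $a$.

The torsion abelian group $Z(G)/L\le\Gamma$ therefore has finite subgroups of bounded order, so it is finite. Hence $Z(G)$ is finitely generated. ∎

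The next result gives rational versions of the conclusions of Damian and Stark with no hypothesis on the group.

**Corollary 6.2.** *Let $X$ be a connected regular cover of a finite $n$-dimensional complex $Y$, with deck group $\Gamma$. Suppose that $H_*(X;\mathbb Q)$ is finite-dimensional, with top degree $h$. Then $\mathrm{cd}_{\mathbb Q}\Gamma\le n-h$. If $Y$ is a closed orientable $n$-manifold, then $\Gamma$ is a rational Poincaré duality group of dimension $n-h$.*

*Proof.* Apply Theorem C to the cellular chains of $X$. In the manifold case, the abutment of (2) is $H^j(Y;\mathbb Q\Gamma)\cong H_{n-j}(X;\mathbb Q)$. Its lowest nonzero degree is $n-h$. Its highest is $n$, where it is one-dimensional. By the corner principle, $H^*(\Gamma;\mathbb Q\Gamma)$ is one-dimensional and lies in degree $n-h$. ∎

Burghelea's conjecture at an element $g\in G$ of infinite order asserts that $\varprojlim_jH_{*+2j}(C_G(g)/\langle g\rangle;\mathbb Q)=0$, where the limit is taken along the Gysin maps [Bu, EM].

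**Corollary 6.3.** *Burghelea's conjecture holds at every element of infinite order whose centraliser is of type FP over $\mathbb Q$. In particular, it holds for all semihyperbolic groups, and so all biautomatic groups, of finite rational cohomological dimension.*

*Proof.* Apply Theorem B to $C_G(g)$. Centralisers of elements in semihyperbolic groups are semihyperbolic, and semihyperbolic groups are $FP_\infty$ [AB]. ∎

**Corollary 6.4.** *Let $M$ be a smooth closed oriented aspherical manifold satisfying the block Borel conjecture. Consider a smooth $M$-bundle whose structure group consists of diffeomorphisms homotopic to the identity. Then all its rational tautological classes of positive degree vanish.*

*Proof.* The main theorem of [HLLR] is this statement under the extra hypothesis that $M$ satisfies the central part of Burghelea's conjecture. Theorem B supplies that hypothesis. ∎

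We end by returning to string topology. Let $M$ be a smooth closed connected oriented aspherical $n$-manifold, with $G=\pi_1M$. The isomorphisms of [V] give
$$H_n(LM;\mathbb Q)\cong HH_n(\mathbb QG)\cong HH^0(\mathbb QG)=Z(\mathbb QG),$$
compatibly with the decompositions by conjugacy classes. The algebra $\mathbb QG$ is *exact Calabi–Yau* if the class of some central unit lies in the image of Connes' map $HC_{n-1}(\mathbb QG)\to HH_n(\mathbb QG)$. Davison [Dav] showed that this forces $G$ to have nontrivial centre. The converse also holds.

**Corollary 6.5.** *$\mathbb QG$ is exact Calabi–Yau if and only if $Z(G)\ne1$.*

*Proof.* Let $1\ne z\in Z(G)$. By Burghelea's computation [Bu], the $z$-component of $HC_n(\mathbb QG)$ is $H_n(G/\langle z\rangle;\mathbb Q)$. This vanishes by Theorem B. By exactness of $HC_{n-1}\to HH_n\to HC_n$, the class of the central unit $z$ comes from $HC_{n-1}$. The other direction is Davison's. ∎
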